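\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\cm}{{\cal M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{\left\Vert #1\right\Vert}
\begin{document}
\title{A generalization of Akcoglu's ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Akcoglu's maximal inequality and individual ergodic theorem for every positive contraction on the $L^p$-space of an arbitrary von Neumann algebra, $1<p<\infty$. The constant is the best possible for $p\ge 2$, and is within a factor of four of the best possible for $p<2$.
\end{abstract}

\section{Introduction}
Let $1<p<\infty$, let $T$ be a positive linear contraction on the $L^p$-space of a measure space, and put
\[
A_n=A_n(T):=\frac1n\sum_{k=0}^{n-1}T^k .
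\]
Akcoglu \cite{A} proved that
\begin{align}\label{akc}
\Big\Vert\sup_{n\ge1}|A_nf|\Big\Vert_p\le\frac p{p-1}\nn f_p ,
\end{align}
and deduced that $A_nf$ converges almost everywhere. His proof dilates $T$ to a positive isometry.

For a von Neumann algebra with a trace, Junge and Xu \cite{JX2} obtained the analogue of (\ref{akc}) for positive maps which are contractive on both $L^1$ and $L^\infty$. This leaves the question whether contractivity on the one space $L^p$ is enough. Akcoglu's method is not available, because for $p\ne2$ there are completely positive contractions with no isometric dilation on any noncommutative $L^p$-space \cite{JL}. The closest earlier work that we know of is by Hong, Ray and Wang \cite{HRW}. They state the question as an open problem, and settle it for positive isometries and for strong limits of convex combinations of positive Lamperti contractions. Power bounded groups of positive operators were treated in \cite{HLW}.

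Here we answer the question in general. The starting point is Ozawa's proof of the inequality of Audenaert et al., which Ogata \cite{O} carried over to von Neumann algebras. In that proof a positive increment is paired with a power $z^s$, $0<s\le1$, and operator monotonicity allows $z$ to be replaced by a common majorant of the operators involved (see \cite[Lemma 2.1]{O}). We attach to the ergodic averages an increasing sequence to which this step applies, with $s=1/(p-1)$. For $p<2$ this power is not operator monotone, and we construct a different majorant by means of Markov's inequality for polynomials. No dilation is needed, even in the commutative case.

Let $\cm$ be a von Neumann algebra, $L^p=L^p(\cm)$ its Haagerup $L^p$-space, and $L^p_+$ the positive cone. (The facts we use are listed in the Appendix.) If $\cm$ has a faithful normal semifinite trace $\tau$, one may read $L^p(\cm,\tau)$ for $L^p$ throughout. A linear map on $L^p$ is positive if it preserves $L^p_+$. We write $q:=p/(p-1)$ and
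\[
C_p:=\begin{cases}q,&2\le p<\infty,\\ q\lceil q\rceil,&1<p<2.\end{cases}
\]

\begin{prop}\label{main}
Let $\cm$ be a von Neumann algebra, $1<p<\infty$, and $T$ a positive contraction on $L^p(\cm)$. For every $x\in L^p_+$ there is $a\in L^p_+$ such that
\begin{align}\label{mi}
A_nx\le a\quad\text{for all }n\ge1,\qquad \nn a_p\le C_p\nn x_p .
\end{align}
Any constant $C$ which can replace $C_p$ for all $\cm$, $T$ and $x$ satisfies
\begin{align}\label{low}
C\ge\max\Big\{q,\ \frac1{\sin^{2}(\pi/2q)}\Big\}.
\end{align}
\end{prop}
In the notation of \cite{JX2}, (\ref{mi}) reads $\Vert\sup^+_nA_nx\Vert_p\le C_p\nn x_p$. The inequality for general $x$ follows, with constant $4C_p$, by splitting $x$ into four positive parts. By (\ref{low}), $C_p$ is optimal for $p\ge2$. For $p<2$ it exceeds the optimal constant by a factor of at most $\pi^2\lceil q\rceil/(4q)<4$; we do not determine the exact value in this range. In particular the order $(p-1)^{-2}$, found in \cite{JX2} for maps contractive on $L^1$ and $L^\infty$, is the correct one for all positive contractions.

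Since $L^p$ is reflexive, $A_n$ converges strongly to a projection $F$ onto the fixed points of $T$. Proposition \ref{main} improves this to an individual ergodic theorem.

\begin{cor}\label{ind}
Let $T$ be as in Proposition \ref{main}. For every self-adjoint $x\in L^p$ there are $b\in L^p_+$ and positive numbers $\varepsilon_n\to0$ such that
\begin{align}\label{ord}
-\varepsilon_nb\le A_nx-Fx\le\varepsilon_nb,\qquad n\ge1 .
\end{align}
If $\tau$ is a faithful normal semifinite trace on $\cm$, then $A_nx\to Fx$ bilaterally almost uniformly for every $x\in L^p(\cm,\tau)$. That is, for each $\delta>0$ there is a projection $e\in\cm$ with $\tau(1-e)<\delta$ and $\nn{e(A_nx-Fx)e}_\infty\to0$.
\end{cor}

The maximal inequality also holds in continuous time.

\begin{cor}\label{semi}
Let $(T_t)_{t\ge0}$ be a strongly continuous semigroup of positive contractions on $L^p(\cm)$, $1<p<\infty$. For every $x\in L^p_+$ there is $a\in L^p_+$ with $\nn a_p\le C_p\nn x_p$ and
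\[
\frac1t\int_0^tT_sx\,ds\le a\qquad\text{for all }t>0 .
\]
\end{cor}

As an example without a trace, let $\varphi$ be a faithful normal state with density $D\in L^1$, and let $\Phi$ be a positive map on $\cm$ with $\Phi(1)\le1$ and $\varphi\circ\Phi\le\varphi$. By \cite[Theorem 5.1]{HJX}, the map
\[
D^{\frac1{2p}}xD^{\frac1{2p}}\mapsto D^{\frac1{2p}}\Phi(x)D^{\frac1{2p}},\qquad x\in\cm,
\]
extends to a positive contraction on $L^p$. Hence (\ref{mi}) and (\ref{ord}) hold for it. The non-tracial theorem of \cite[Section 7]{JX2} requires in addition that $\Phi$ commute with the modular group of $\varphi$.

Several steps below have precedents. The dual description of majorants is due to Junge \cite{J}. Telescoping $q$-th powers is a classical way to prove the dual Doob inequality \cite{G}, whose noncommutative version with the sharp constant $q$, for $q\le2$, is in \cite{SZ}. Bounding a first order coefficient by Markov's inequality is the polynomial method, as used for instance in \cite{CGTH}. The lower bound follows the use of triangular truncation in \cite{JX1}, together with Neveu's approximation of martingales by ergodic averages \cite{N}.

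\section{Proof of Proposition \ref{main}}
We begin with a lemma which takes the place of operator monotonicity for arbitrary positive powers. Put $K_q:=1$ for $1<q\le2$ and $K_q:=\lceil q\rceil$ for $q>2$, so that $C_p=qK_q$.

\begin{lem}\label{key}
Let $1<q<\infty$ and $p=q/(q-1)$, and let $0\le z_1\le\cdots\le z_N$ be elements of $L^q$. Then there is $b\in L^p_+$ such that
\[
z_j^{q-1}\le b\quad(1\le j\le N),\qquad\nn b_p\le K_q\nn{z_N}_q^{q-1}.
\]
\end{lem}
{\it Proof.}
By homogeneity we may assume $\nn{z_N}_q=1$. If $q\le2$, then $b:=z_N^{q-1}$ has the required properties by Lemma \ref{mono}.

Next suppose that $q=m\ge3$ is an integer. By Lemma \ref{dual}, it is enough to show that
\begin{align}\label{goal}
\sum_{j=1}^N\tr\big(z_j^{m-1}g_j\big)\le m
\end{align}
whenever $g_1,\dots,g_N\in L^m_+$ and $\Vert\sum_jg_j\Vert_m=1$. Put $G_0:=0$, $G_j:=g_1+\cdots+g_j$ and $z_{N+1}:=z_N$. For real $s$, define
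\[
w_j(s):=(1-s)z_j+sG_{j-1}\qquad(1\le j\le N+1)
\]
and
\[
P(s):=ms\sum_{j=1}^N\tr\big(w_j(s)^{m-1}g_j\big).
\]
A product of $m$ elements of $L^m$ lies in $L^1$. Expanding the powers therefore shows that $P$ is a polynomial of degree at most $m$, and
\begin{align}\label{der}
P'(0)=m\sum_{j=1}^N\tr\big(z_j^{m-1}g_j\big).
\end{align}
Let $0\le s\le1$. Then $w_j(s)\ge0$, so that $P(s)\ge0$. As $z_j\le z_{j+1}$, we also have
\[
0\le w_j(s)+sg_j=(1-s)z_j+sG_j\le w_{j+1}(s).
\]
Lemma \ref{tan} now gives
\begin{align*}
ms\tr\big(w_j(s)^{m-1}g_j\big)
&\le\nn{w_j(s)+sg_j}_m^m-\nn{w_j(s)}_m^m\\
&\le\nn{w_{j+1}(s)}_m^m-\nn{w_j(s)}_m^m .
\end{align*}
Summing over $j$, we get
\[
0\le P(s)\le\nn{(1-s)z_N+sG_N}_m^m\le1,\qquad0\le s\le1 .
\]
By Lemma \ref{mar}, $P'(0)\le m^2$. In view of (\ref{der}), this is (\ref{goal}).

Finally let $q>2$ be arbitrary, and put $m:=\lceil q\rceil$. Both of the exponents
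\[
\theta:=\frac qm,\qquad\sigma:=\frac{q-1}q\cdot\frac m{m-1}
\]
lie in $(0,1]$. By Lemma \ref{mono}, the elements $z_j^\theta\in L^m_+$ increase with $j$, and $\nn{z_N^\theta}_m=1$. The integer case yields $c\in L^{m/(m-1)}_+$ with
\[
z_j^{\theta(m-1)}\le c\quad(1\le j\le N),\qquad\nn c_{m/(m-1)}\le m .
\]
Put $b:=c^\sigma$. Since $\theta(m-1)\sigma=q-1$, a second application of Lemma \ref{mono} gives $z_j^{q-1}\le b$. Since $\sigma p=m/(m-1)$, we have $b\in L^p_+$ and $\nn b_p\le m^\sigma\le m$.
$\square$

\bigskip\noindent
{\it Proof of Proposition \ref{main}.}
Let $S$ be the adjoint of $T$, defined by $\tr((Tx)y)=\tr(x(Sy))$. It is a positive contraction on $L^q$. Fix $y_1,\dots,y_N\in L^q_+$, and put
\[
g_j:=\sum_{n=N-j+1}^N\frac{y_n}n,\qquad1\le j\le N .
\]
The term $y_n/n$ occurs in exactly $n$ of these sums. Hence
\begin{align}\label{gs}
0\le g_1\le\cdots\le g_N,\qquad\sum_{j=1}^Ng_j=\sum_{n=1}^Ny_n .
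\end{align}
Define $z_0:=0$ and
\begin{align}\label{rec}
z_j:=g_j+Sz_{j-1},\qquad1\le j\le N .
\end{align}
The last of these elements is
\begin{align}\label{zn}
z_N=\sum_{k=0}^{N-1}S^kg_{N-k}
=\sum_{k=0}^{N-1}\sum_{n=k+1}^N\frac{S^ky_n}n
=\sum_{n=1}^NA_n(S)y_n .
\end{align}
We have $z_1-z_0=g_1\ge0$ and
\[
z_{j+1}-z_j=(g_{j+1}-g_j)+S(z_j-z_{j-1}),\qquad 1\le j<N.
\]
As $S$ is positive, induction gives $0\le z_1\le\cdots\le z_N$. Let $b$ be the majorant provided by Lemma \ref{key} for this sequence.

Since $S$ is a contraction, (\ref{rec}) and Lemma \ref{tan} give
\[
\nn{z_{j-1}}_q^q\ge\nn{Sz_{j-1}}_q^q=\nn{z_j-g_j}_q^q
\ge\nn{z_j}_q^q-q\tr\big(z_j^{q-1}g_j\big).
\]
We sum over $j$, replace each $z_j^{q-1}$ by $b$, and use (\ref{gs}):
\begin{align*}
\nn{z_N}_q^q
&\le q\sum_{j=1}^N\tr\big(z_j^{q-1}g_j\big)
\le q\tr\Big(b\sum_{n=1}^Ny_n\Big)\\
&\le qK_q\nn{z_N}_q^{q-1}\Big\Vert\sum_{n=1}^Ny_n\Big\Vert_q .
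\end{align*}
Thus $\nn{z_N}_q\le C_p\Vert\sum_ny_n\Vert_q$. By (\ref{zn}) and H\"older's inequality,
\[
\sum_{n=1}^N\tr\big((A_nx)y_n\big)=\tr(xz_N)
\le C_p\nn x_p\Big\Vert\sum_{n=1}^Ny_n\Big\Vert_q .
\]
As $N$ and $y_1,\dots,y_N$ were arbitrary, Lemma \ref{dual} gives (\ref{mi}).

We turn to (\ref{low}). Suppose that (\ref{mi}) always holds with a constant $C$ in place of $C_p$. For the right shift on $\ell^p(\{1,2,\dots\})$ we have
\[
(A_nx)(n)=\frac{x(1)+\cdots+x(n)}n .
\]
So $C$ is at least the best constant in Hardy's inequality, which is $q$ \cite[Theorem 326]{HLP}.

For the second bound, take $\cm=M_N({\mathbb C})$ with matrix units $e_{ij}$. For an integer $R\ge2$, let
\[
Tx:=dxd,\qquad d:=\sum_{i=1}^N\exp(-R^{-2i})\,e_{ii}.
\]
This is a positive contraction. The map $A_n$ multiplies the $(i,j)$ entry by $\frac1n\sum_{l=0}^{n-1}e^{-l\lambda}$, where $\lambda=R^{-2i}+R^{-2j}$. This factor lies between $e^{-n\lambda}$ and $\min\{1,\frac1n+\frac1{n\lambda}\}$. For $n=R^{2k-1}$, $1\le k\le N$, and $R\to\infty$, it therefore tends to $1$ if $i,j\ge k$, and to $0$ otherwise. In other words,
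\[
A_{R^{2k-1}}x\to E_kxE_k,\qquad E_k:=\sum_{i=k}^Ne_{ii}.
\]
Applying Lemma \ref{dual} and letting $R\to\infty$, we obtain
\[
\tr\Big(x\sum_kE_ky_kE_k\Big)\le C\nn x_p\Big\Vert\sum_ky_k\Big\Vert_q
\]
for all positive matrices $x,y_1,\dots,y_N$. Hence $\Vert\sum_kE_ky_kE_k\Vert_q\le C\Vert\sum_ky_k\Vert_q$.

Given a matrix $X$, choose $y_k:=X^*e_{kk}X$. Then $\sum_ky_k=X^*X$ and $\sum_kE_ky_kE_k=U^*U$, where $U:=\sum_ke_{kk}XE_k$ is the upper triangular part of $X$. Thus
\begin{align}\label{tri}
\nn U_{2q}^2\le C\nn X_{2q}^2 .
\end{align}
For a trigonometric polynomial $f$ on the circle, let $X_N(f):=(\hat f(j-i))_{i,j=1}^N$. Its upper triangular part is $X_N(P_+f)$, where $P_+$ is the Riesz projection onto the nonnegative frequencies. The matrices $X_N(f)$ have a fixed band width and norm at most $\nn f_\infty$. So the normalized trace of each power of $X_N(f)^*X_N(f)$ converges to the mean of the same power of $|f|^2$. By polynomial approximation,
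\[
\lim_{N\to\infty}\frac1N\nn{X_N(f)}_{2q}^{2q}=\nn f_{2q}^{2q},
\]
and likewise for $P_+f$. Hence (\ref{tri}) implies $\nn{P_+f}_{2q}^2\le C\nn f_{2q}^2$. The norm of $P_+$ on $L^r$ of the circle is $1/\sin(\pi/r)$ for $1<r<\infty$ \cite{HV}. (We need only the lower estimate, which goes back to Gohberg and Krupnik.) Taking $r=2q$ completes the proof of (\ref{low}).
$\square$

\bigskip\noindent
{\it Proof of Corollary \ref{ind}.}
Let $x$ be self-adjoint and put $x':=x-Fx$, so that $A_nx'=A_nx-Fx$. The element $x'$ is the norm limit of
\[
x-A_mx=(1-T)\frac1m\sum_{k=1}^{m-1}\sum_{l=0}^{k-1}T^lx .
\]
As $T$ preserves self-adjointness, for each $k\ge1$ we can write
\[
x'=(1-T)v_k+r_k,\qquad\nn{r_k}_p\le4^{-k},
\]
with $v_k$ and $r_k$ self-adjoint. Proposition \ref{main}, applied to $|r_k|$, gives $a_k\in L^p_+$ with
\[
\pm A_nr_k\le A_n|r_k|\le a_k\quad(n\ge1),\qquad\nn{a_k}_p\le C_p4^{-k}.
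\]
Put $d_{k,n}:=|v_k|+T^n|v_k|$, and fix $\gamma$ with $1/p<\gamma<1$. Since $\nn{d_{k,n}}_p\le2\nn{v_k}_p$, the series in
\[
c_k:=\Big(\sum_{n=1}^\infty n^{-\gamma p}d_{k,n}^{\,p}\Big)^{1/p}
\]
converges in $L^1$, and $c_k\in L^p_+$. By Lemma \ref{mono}, $d_{k,n}\le n^\gamma c_k$. Therefore
\[
\pm A_nx'=\pm\frac{v_k-T^nv_k}n\pm A_nr_k\le n^{\gamma-1}c_k+a_k
\]
for all $n$ and $k$. It follows that (\ref{ord}) holds with
\begin{align*}
b&:=\sum_{k=1}^\infty\Big(2^ka_k+\frac{2^{-k}c_k}{1+\nn{c_k}_p}\Big)\in L^p_+,\\
\varepsilon_n&:=\min_{1\le k\le n}\Big(2^{-k}+n^{\gamma-1}2^k\big(1+\nn{c_k}_p\big)\Big).
\end{align*}
We have $\limsup_n\varepsilon_n\le2^{-k}$ for every $k$, so $\varepsilon_n\to0$.

Now let $\tau$ be a trace as in the statement, and let $x\in L^p(\cm,\tau)$. Adding the data for the real and imaginary parts of $x$, we find one $b$ and one sequence $\varepsilon_n\to0$ for which both parts satisfy (\ref{ord}). Let $e$ be the spectral projection of $b$ for $[0,R]$. Then
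\[
\tau(1-e)\le R^{-p}\nn b_p^p,\qquad\nn{e(A_nx-Fx)e}_\infty\le2R\varepsilon_n .
\]
It remains to take $R$ large.
$\square$

\bigskip\noindent
{\it Proof of Corollary \ref{semi}.}
Write $B_tx:=\frac1t\int_0^tT_sx\,ds$. By strong continuity, the Riemann sums $A_{\lceil mt\rceil}(T_{1/m})x$ converge to $B_tx$ in norm as $m\to\infty$. Let $t_1,\dots,t_N>0$ and $y_1,\dots,y_N\in L^q_+$. We apply Proposition \ref{main} and Lemma \ref{dual} to $T_{1/m}$, and let $m\to\infty$. This gives
\[
\sum_{i=1}^N\tr\big((B_{t_i}x)y_i\big)\le C_p\nn x_p\Big\Vert\sum_{i=1}^Ny_i\Big\Vert_q .
\]
Lemma \ref{dual}, applied to the family $(B_tx)_{t>0}$, yields $a$.
$\square$

\appendix
\section{Appendix}
We recall the following facts from \cite{T,PX}. The spaces $L^r=L^r(\cm)$, $1\le r<\infty$, are Banach spaces contained in one $*$-algebra of measurable operators, from which they inherit their order. The cones $L^r_+$ are closed. There is a positive functional $\tr$ on $L^1$ with $|\tr(x)|\le\nn x_1$ and $\nn x_r^r=\tr(|x|^r)$. If $x\in L^r_+$ and $0<s\le r$, then $x^s\in L^{r/s}_+$ and $\nn{x^s}_{r/s}=\nn x_r^s$. H\"older's inequality holds for products.

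For conjugate exponents $1<p,q<\infty$, the pairing $\tr(xy)=\tr(yx)$ identifies $L^q$ with the dual of $L^p$, and it is real on self-adjoint elements. An element $y\in L^q$ is positive if and only if $\tr(xy)\ge0$ for all $x\in L^p_+$. If $\tau$ is a faithful normal semifinite trace, then $L^p(\cm)$ is isometrically order isomorphic to $L^p(\cm,\tau)$, and all these facts also hold in the latter spaces with $\tr=\tau$.

\begin{lem}\label{mono}
Let $1\le r<\infty$ and $0<s\le1$. If $0\le x\le y$ in $L^r$, then $x^s\le y^s$.
\end{lem}
{\it Proof.}
This is the L\"owner--Heinz inequality for measurable operators. For $s<1$ it follows from $(y+\lambda)^{-1}\le(x+\lambda)^{-1}$, $\lambda>0$, and the formula
\[
t^s=\frac{\sin\pi s}\pi\int_0^\infty\Big(1-\frac\lambda{t+\lambda}\Big)\lambda^{s-1}d\lambda ,\qquad t\ge0.\quad\square
\]

\begin{lem}\label{tan}
Let $1<q<\infty$ and $x,y\in L^q_+$. Then
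\[
\nn y_q^q\ge\nn x_q^q+q\tr\big(x^{q-1}(y-x)\big).
\]
In particular, $x\le y$ implies $\nn x_q\le\nn y_q$.
\end{lem}
{\it Proof.}
By the inequalities of H\"older and Young,
\[
q\tr(x^{q-1}y)\le q\nn x_q^{q-1}\nn y_q\le(q-1)\nn x_q^q+\nn y_q^q .
\]
Subtract $q\tr(x^q)=q\nn x_q^q$ from both sides.
$\square$

\begin{lem}\label{dual}
Let $1<p,q<\infty$ be conjugate exponents, $(x_i)_{i\in I}$ a family in $L^p_+$, and $K\ge0$. There is $a\in L^p_+$ with $\nn a_p\le K$ and $x_i\le a$ for all $i$ if and only if
\begin{align}\label{du}
\sum_i\tr(x_iy_i)\le K\Big\Vert\sum_iy_i\Big\Vert_q
\end{align}
for every finitely supported family $(y_i)_{i\in I}$ in $L^q_+$.
\end{lem}
{\it Proof.}
This is the duality of \cite{J}, and we include the argument. If $a$ exists, then $\sum_i\tr(x_iy_i)\le\tr(a\sum_iy_i)$, and (\ref{du}) follows from H\"older's inequality.

Assume (\ref{du}). The set ${\cal B}:=\{a\in L^p_+:\nn a_p\le K\}$ is convex and weakly compact, and each condition $x_i\le a$ defines a weakly closed subset of it. So we may assume that $I$ is finite. The set
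\[
{\cal C}:=\{(a-c_i)_{i\in I}:a\in{\cal B},\ c_i\in L^p_+\}
\]
is convex and weakly closed in the real space of self-adjoint $I$-tuples. We have to show that it contains $(x_i)$. If it does not, the Hahn--Banach theorem gives self-adjoint $y_i\in L^q$ with
\[
\sum_i\tr(x_iy_i)>\sup_{a\in{\cal B},\,c_i\ge0}\ \sum_i\tr\big((a-c_i)y_i\big).
\]
As the supremum is finite, every $y_i$ is positive. As the inequality is strict, $y:=\sum_iy_i$ is not zero. The choice $c_i=0$, $a=Ky^{q-1}/\nn y_q^{q-1}$ shows that the supremum is at least $K\nn y_q$. This contradicts (\ref{du}).
$\square$

\begin{lem}\label{mar}
If $P$ is a polynomial of degree at most $m$ and $0\le P(s)\le1$ for $0\le s\le1$, then $|P'(0)|\le m^2$.
\end{lem}
{\it Proof.}
Markov's inequality \cite[Section 5.1]{BE} states that a polynomial $Q$ of degree at most $m$ with $|Q|\le1$ on $[-1,1]$ satisfies $|Q'|\le m^2$ there. Apply it to $Q(t):=2P(\frac{1+t}2)-1$, for which $Q'(-1)=P'(0)$.
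$\square$

\end{document}
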